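\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,booktabs,a4wide}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathscr H}
\newcommand{\BB}{\mathcal B}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Ver}{\mathrm{Ver}}

\begin{document}

\title[A modular Thoma theorem]{A modular Thoma theorem for symmetric groups and cyclotomic Hecke algebras, and applications}
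\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the indecomposable Brauer characters of the infinite symmetric group in every characteristic $p>0$. Thoma's two sequences of parameters are replaced by one sequence for each simple object of the higher Verlinde category $\Ver_{p^\infty}$. We solve the same problem for the infinite Hecke algebra at a complex root of unity, and for cyclotomic Hecke algebras with separated cyclotomic parameters. The proof splits the Murnaghan--Nakayama rule along the runners of an abacus and passes to a limit along Rouquier cores. As an application, we show that in every symmetric tensor category of moderate growth in characteristic $p$ the growth dimension is additive and multiplicative, and takes values in $\bigcup_s\Z[2\cos(\pi/p^s)]$, as predicted by the conjecture of Benson, Etingof and Ostrik.
\end{abstract}
\maketitle
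\tableofcontents

\section{Introduction}

\subsection{Background}
The Murnaghan--Nakayama rule computes the characters of the symmetric group $\Sy_n$ one cycle at a time. Starting from Shoji's Frobenius formula \cite{Sho}, Jing and Liu \cite{JL} obtained such a rule for the generic cyclotomic Hecke algebra $\HH_{m,n}(q,\mathbf u)$. One of their applications is a Regev-type formula, in which a positive combination of irreducible characters factors over the cycles of a standard element, for all $n$ at once.

For symmetric groups over $\C$, the characters that factor in this way were classified by Thoma \cite{Tho} in 1964. Once normalized, they are the indecomposable characters of $\Sy_\infty=\bigcup_n\Sy_n$, and a cycle of length $j\ge2$ contributes the factor
\begin{equation}\label{e:thoma}
\sum_r\alpha_r^j+(-1)^{j-1}\sum_r\beta_r^j,\qquad \alpha_r,\beta_r\ge0,\quad \sum_r(\alpha_r+\beta_r)\le1 .
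\end{equation}
This is equivalent to the classification of totally positive sequences \cite{ASW,Edr}, and it is the starting point of asymptotic representation theory \cite{BO}. Vershik and Kerov \cite{VK} treated the semisimple Hecke algebra, and Matveev \cite{Mtv} proved Kerov's conjectured analogue for Macdonald polynomials.

In the non-semisimple case further characters are known to exist. At roots of unity there are Wenzl's positive Markov traces \cite{Wen}. In characteristic $p$, Baranov and Kleshchev \cite{BK} determined the maximal ideals of the group algebra of $\Sy_\infty$ for odd $p$, and Coulembier \cite{Cou2} studied the systems of $\Sy_n$-modules that come from symmetric tensor categories. The basic such categories are the higher Verlinde categories $\Ver_p\subset\Ver_{p^2}\subset\cdots$ of \cite{BEO,Cou1}. Benson, Etingof and Ostrik conjecture that every symmetric tensor category of moderate growth has a fibre functor to their union $\Ver_{p^\infty}$. This would be the analogue of Deligne's theorem \cite{Del}. For Frobenius exact categories it was proved by Coulembier, Etingof and Ostrik \cite{CEO}.

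\subsection{Aims}
Our first aim is to prove Thoma's theorem in the modular case. We are not aware of an earlier classification for any prime or any root of unity. The usual proofs rest on explicit formulas for irreducible characters, which are not available for $\Sy_n$ in characteristic $p$. We show that a small supply of projective characters is enough. They belong to blocks of defect zero and to Rouquier blocks, whose decomposition numbers were studied in \cite{CT,LM,Tur}. In characteristic $p$ these blocks reduce the problem to another instance of itself, and this recursion produces the parameters of $\Ver_{p^\infty}$.

Our second aim is to apply the classification to cyclotomic Hecke algebras and to tensor categories.

\subsection{Main results}
Let $\HH_0\subset\HH_1\subset\cdots$ be a tower of finite-dimensional algebras. A \emph{Brauer character} of its union is a sequence $(\chi_n)$, where $\chi_n$ is a nonnegative real combination of classes of simple $\HH_n$-modules of total dimension $1$, and $\chi_{n+1}$ restricts to $\chi_n$. The extreme points of this convex set are called \emph{indecomposable}. For $\Sy_\infty$ in characteristic $p$ we regard $(\chi_n)$ as a function on $p$-regular elements. For complex algebras we regard it as a trace.

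Let $L=(k_1,k_2,\dots)$ be a sequence of integers with $1\le k_1\le p-1$ and $1\le k_i\le p$, almost all equal to $1$. For $j$ prime to $p$ put
\[
d_j(L)=\prod_{i\ge1}\frac{\sin(jk_i\pi/p^i)}{\sin(j\pi/p^i)},\qquad d(L)=d_1(L).
\]
These sequences index the simple objects of $\Ver_{p^\infty}$, and $d(L)$ is the Frobenius--Perron dimension \cite{BEO}. The proofs do not use this interpretation.

\begin{mainthm}[Theorem \ref{t:main} and Lemma \ref{l:ring}]\label{t:A}
The indecomposable Brauer characters of $\Sy_\infty$ in characteristic $p$ are in bijection with the at most countable multisets of pairs $(\alpha_r,L_r)$ such that $\alpha_r>0$ and $\sum_r\alpha_rd(L_r)\le1$. The value on a $p$-regular permutation with $m_j$ cycles of length $j$ is
\[
\prod_{j\ge2}\Big(\sum_r d_j(L_r)\,\alpha_r^{\,j}\Big)^{m_j}.
\]
\end{mainthm}

At a complex root of unity only the first entry of $L$ survives. The case $m=1$ of the next theorem is the Hecke algebra of type $A$.

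\begin{mainthm}[Sec.~\ref{s:cyc}]\label{t:B}
Let $e\ge2$ and $q=\exp(\pi\ii/e)$. Let $u_1,\dots,u_m\in\C^\times$ satisfy $u_s/u_{s'}\notin q^{2\Z}$ for $s\ne s'$. The indecomposable Brauer characters $\chi$ of $\bigcup_n\HH_{m,n}(q,\mathbf u)$ are in bijection with the families of numbers $\gamma_s\ge0$ and $\alpha_{s,k,1}\ge\alpha_{s,k,2}\ge\dots\ge0$, for $1\le s\le m$ and $1\le k<e$, such that
\[
\sum_s\gamma_s+\sum_{s,k,i}\frac{\sin(k\pi/e)}{\sin(\pi/e)}\,\alpha_{s,k,i}=1.
\]
On Shoji's standard elements, $\chi(g(\boldsymbol\mu))=\prod_{r,j}\chi^{(r)}(\mu_j^{(r)})$, where
\begin{gather*}
(q-q^{-1})\sum_{n\ge1}\chi^{(r)}(n)z^n=\sum_{s=1}^mu_s^r\,Q_1(z)\cdots Q_{s-1}(z)\big(Q_s(z)-1\big),\\
Q_s(z)=\exp\big((q-q^{-1})\gamma_sz\big)\prod_{k,i}\frac{1-q^{-k}\alpha_{s,k,i}z}{1-q^{k}\alpha_{s,k,i}z}.
\end{gather*}
\end{mainthm}

Table \ref{tab} compares these results with the classical one. We do not treat cyclotomic parameters lying in a common $q^2$-orbit, or Hecke algebras with $q^2\neq1$ in positive characteristic.

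\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
\textbf{Tower} & \textbf{One sequence of parameters for each}\\ \midrule
$\Sy_n$ in characteristic $0$ & parity (even or odd)\\
Hecke algebra, $q=\exp(\pi\ii/e)$ & $k=1,\dots,e-1$\\
cyclotomic Hecke algebra as in Theorem \ref{t:B} & pair $(s,k)$\\
$\Sy_n$ in characteristic $p$ & simple object of $\Ver_{p^\infty}$\\ \bottomrule
\end{tabular}
\medskip
\caption{Thoma parameters of four towers}\label{tab}
\end{table}

Finally, let $\mathcal C$ be a symmetric tensor category over an algebraically closed field of characteristic $p$. Thus $\mathcal C$ is abelian and rigid, its objects have finite length, and the endomorphisms of the unit are scalars. The \emph{growth dimension} of an object is $\gd(X)=\lim_n\len(X^{\otimes n})^{1/n}$, and $\mathcal C$ has \emph{moderate growth} if this is always finite.

\begin{mainthm}[Sec.~\ref{s:tensor}]\label{t:C}
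If $\mathcal C$ has moderate growth, then $\gd$ is additive on short exact sequences and multiplicative on tensor products. Each $\gd(X)$ is a finite sum of numbers $d(L)$. In particular it is an algebraic integer in $\Z[2\cos(\pi/p^s)]$ for some $s$.
\end{mainthm}

For Frobenius exact categories this follows from \cite{CEO}. In general it is what the conjecture of \cite{BEO} predicts for $\gd$. We do not construct the conjectured fibre functor.

\subsection{Organization}
Sec.~\ref{s:pre} translates the problem into symmetric functions. Sec.~\ref{s:exist} constructs the characters in our list. Sec.~\ref{s:abacus} contains the combinatorics of the abacus, and Sec.~\ref{s:main} proves that the list is complete. Theorems \ref{t:B} and \ref{t:C} are deduced in Secs.~\ref{s:cyc} and \ref{s:tensor}.

\section{Preliminaries}\label{s:pre}

\subsection{Projective characters and positive specializations}
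We treat two cases together.
\begin{itemize}
\item[(H)] $\HH_n$ is the Hecke algebra of $\Sy_n$ over $\C$, with quadratic relation $(g-q)(g+q^{-1})=0$, where $q=\exp(\pi\ii/e)$ and $e\ge2$.
\item[(S)] $\HH_n$ is the group algebra of $\Sy_n$ over an algebraically closed field of characteristic $p$, and $e=p$.
\end{itemize}
Let $\Lambda$ be the ring of symmetric functions over $\R$. We use the notation $p_j,h_j,e_j,s_\la$ of \cite{Mac}, square brackets for plethystic substitution, and $H[zX]=\sum_jh_j[X]z^j$. Put $\Gamma=\R[p_j: e\nmid j]$. For a simple $\HH_n$-module $D$ put $P_D=\sum_\la[S^\la:D]s_\la$, where $S^\la$ is the Specht module. Let $\Gamma_+$ be the cone of nonnegative combinations of the $P_D$. The following facts are standard \cite{JK,Mat}.
\begin{itemize}
\item[(P1)] The $P_D$ form a basis of $\Gamma$, and $p_1^n=\sum_D(\dim D)P_D$. If $\kappa$ is an $e$-core, then $s_\kappa$ is one of the $P_D$.
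\item[(P2)] The cone $\Gamma_+$ is stable under multiplication, under $p_1^\perp=\partial/\partial p_1$, and under the operator that adds a box of a given residue. The coproduct of $P_D$ is a nonnegative combination of tensors $P_{D'}\otimes P_{D''}$.
\end{itemize}
Property (P2) says that induction, restriction and projection to a block preserve projective modules. A \emph{positive specialization} is an algebra homomorphism $\vp:\Gamma\to\R$ which is nonnegative on $\Gamma_+$.

\begin{lem}\label{l:ring}
The formula $\chi_n=\sum_D\vp(P_D)[D]$ is a bijection from the positive specializations with $\vp(p_1)=1$ to the indecomposable Brauer characters. In case \textup{(S)} the value of $\chi_n$ on the $p$-regular cycle type $\mu$ is $\vp(p_\mu)$.
\end{lem}
\begin{proof}
Let $\vp$ be a linear form on $\Gamma$, extended arbitrarily to $\Lambda$. Then $\chi_n=\sum_{\la\vdash n}\vp(s_\la)[S^\la]$, which gives the last assertion. By the branching rule, $(\chi_n)$ is a Brauer character exactly when $\vp(1)=1$, $\vp(\Gamma_+)\ge0$ and $\vp(p_1u)=\vp(u)$ for all $u\in\Gamma$. Now use the Kerov--Vershik ring theorem (see \cite{BO}). It states that the extreme forms with these three properties are the multiplicative ones. It holds for every commutative graded algebra with a homogeneous basis having nonnegative structure constants, provided each basis element of degree $n$ has positive coefficient in $p_1^n$.
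\end{proof}

We define specializations by their values on power sums:
\[
(\vp+\vp')(p_j)=\vp(p_j)+\vp'(p_j),\qquad(\vp\cdot\vp')(p_j)=\vp(p_j)\vp'(p_j),\qquad\pi_\theta(p_j)=\theta\delta_{j1}.
\]
For $\theta\ge 0$ the specialization $\pi_\theta$ is positive, and $\vp+\pi_\theta=\vp\circ\exp(\theta p_1^\perp)$. Positivity is preserved by pointwise limits, by the dilations $p_j\mapsto\alpha^jp_j$ with $\alpha>0$, and by sums, in view of (P2). In case (S) it is also preserved by products, because a product of Brauer characters of $\Sy_n$ is a Brauer character.

\subsection{Tilting characters}
Assume case (S). Write $\Delta(\la)$, $\mathsf L(\la)$ and $T(\la)$ for the Weyl, simple and indecomposable tilting modules of $GL_N$, and $T_\la\in\Lambda$ for the character of $T(\la)$ for large $N$. We use the following facts from \cite{Don,Jan}.
\begin{itemize}
\item[(T1)] $T_\la-s_\la$ is a nonnegative combination of $s_\mu$ with $\mu\lhd\la$. Each $e_w$ and each $P_D$ is one of the $T_\la$. The cone spanned by the $T_\la$ is stable under $p_1^\perp$.
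\item[(T2)] $\langle T_\la,s_\mu\rangle=[\Delta(\mu'):\mathsf L(\la')]$.
\item[(T3)] If $\mu,\nu\vdash w$ and $\kappa$ is a partition with $\kappa_i-\kappa_{i+1}=p-1$ for $i<w$, then
\[
\langle T_{\kappa+p\nu},s_{\kappa+p\mu}\rangle=\langle T_\nu,s_\mu\rangle,\qquad[\Delta(\kappa+p\mu):\mathsf L(\kappa+p\nu)]=[\Delta(\mu):\mathsf L(\nu)].
\]
\end{itemize}
For (T3), truncation to a Levi subgroup reduces both left-hand sides to $GL_w$. There, up to a power of the determinant, $M(\kappa+p\nu)\cong\mathrm{St}\otimes M(\nu)^{\mathrm{Fr}}$ for $M=\Delta,\mathsf L,T$, where $\mathrm{St}$ is the Steinberg module.

A multiset $C\subset\C^\times$ is \emph{tilting-positive} if $\sum_{a\in C}|a|<\infty$ and $T_\la(C)\ge0$ for all $\la$. It then contains no negative real number, since $\prod_{a\in C}(1+ay)$ has nonnegative coefficients.

\subsection{Strings and layers}
Put $\ep_k=(-1)^{k-1}$ and $\Omega=\C\setminus(-\infty,0]$. Fractional powers on $\Omega$ are principal values. For $1\le k\le e$ and $i\ge1$ define the \emph{string}
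\[
\Sigma^{(i)}_k=\{\exp(\pi\ii(k-1-2j)/e^i):0\le j<k\},\qquad\Sigma_k=\Sigma_k^{(1)}.
\]
For a sequence $L=(k_1,k_2,\dots)$ with $1\le k_i\le e$, almost all equal to $1$, let $\Sigma_L$ be the multiset of products $\xi_1\xi_2\cdots$ with $\xi_i\in\Sigma^{(i)}_{k_i}$. The absolute values of the arguments of the $\xi_i$ add up to less than $\pi$. Hence
\begin{equation}\label{e:shift}
\Sigma_L\subset\Omega,\qquad\Sigma_{(k_1,k_2,k_3,\dots)}=\Sigma_{k_1}\,\Sigma_{(k_2,k_3,\dots)}^{1/e}.
\end{equation}
We call $L$ \emph{admissible} if $k_1<e$ and, in case (H), $k_i=1$ for all $i\ge2$. Put $d(L)=p_1(\Sigma_L)$. In case (S) we have $p_j(\Sigma_L)=d_j(L)$ for $p\nmid j$. For admissible $L$,
\begin{equation}\label{e:size}
d(L)\ge1,\qquad d(L)\ge\frac{2}{\pi e}\,\#\Sigma_L .
\end{equation}
Indeed, each factor $p_1(\Sigma^{(i)}_{k_i})$ is at least $1$. For $i\ge2$ it is at least $k_i\cos(\pi/2^i)$, and $\prod_{i\ge2}\cos(\pi/2^i)=2/\pi$.

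A \emph{fibre} is a set $\{a:a^e=y\}$ with $y\ne0$. Number its elements $a_1,\dots,a_e$ so that $|\arg a_j|$ is weakly increasing. Then
\begin{equation}\label{e:fibre}
\{a_1,\dots,a_k\}=\Sigma_k\,(\ep_ky)^{1/e}\qquad\text{if }\ep_ky\in\Omega .
\end{equation}
If instead $\ep_ky<0$ and $k<e$, then $a_{k+1}=\overline{a_k}$.

\begin{lem}\label{l:layers}
\textup{(a)} Let two square-summable multisets in $\C^\times$ have the same power sums $p_j$ for all $j\ge2$ with $e\nmid j$. Then the difference of their multiplicity functions is constant on each fibre.

\textup{(b)} Let $C=\bigsqcup_{k=1}^e\Sigma_kB_k^{1/e}$ be square-summable, where the $B_k$ are multisets in $\Omega$. Then $C$ determines all the $B_k$, and the power sums in \textup{(a)} determine $B_1,\dots,B_{e-1}$. If $B_e$ is empty, then $C$ misses a point of every fibre.
\end{lem}
\begin{proof}
Let $m$ be the multiplicity function of a square-summable multiset $C$, and let $\zeta=\exp(2\pi\ii/e)$. Part (a) follows by comparing the poles of
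\[
\sum_{j\ge2}(1-\zeta^j)p_j(C)z^j=\sum_a\big(m(a)-m(\zeta^{-1}a)\big)\frac{(az)^2}{1-az}.
\]
In (b), \eqref{e:fibre} shows that $m(a_j)$ is the sum over $k\ge j$ of the multiplicities of $\ep_ky$ in $B_k$. All the assertions follow from this and (a).
\end{proof}

\section{Construction of positive specializations}\label{s:exist}

\begin{prop}\label{p:exist}
Let $\gamma\ge0$, and let $(\alpha_r,L_r)$ be at most countably many pairs with $\alpha_r>0$, $L_r$ admissible and $\sum_r\alpha_rd(L_r)<\infty$. Then
\begin{equation}\label{e:list}
\vp(p_j)=\gamma\delta_{j1}+\sum_r\alpha_r^{\,j}\,p_j(\Sigma_{L_r})\qquad(e\nmid j)
\end{equation}
defines a positive specialization. It determines $\gamma$ and the multiset of pairs.
\end{prop}
\begin{proof}
By \eqref{e:size} the multiset $\bigsqcup_r\alpha_r\Sigma_{L_r}$ is absolutely summable. Using sums, dilations, limits and, in case (S), products, we reduce positivity to evaluation at one string.

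In case (H) let $k<e$. Then $P_D(\Sigma_k)$ is the quantum dimension of a direct summand of a tensor power of the vector representation of $U_q(\mathfrak{gl}_k)$. This summand is a tilting module. An indecomposable tilting module has positive quantum dimension if its highest weight is in the fundamental alcove, and quantum dimension zero otherwise \cite{AP}. So $P_D(\Sigma_k)\ge0$.

In case (S) let $k\le p$ and $x=\exp(\pi\ii/p^i)$. Then $P_D(\Sigma^{(i)}_k)$ is the value at $x$ of the character of a summand of a tensor power of the tilting $SL_2$-module $T(k-1)$. It therefore suffices to show that all indecomposable tilting characters $t_a$ of $SL_2$ satisfy $t_a(x)\ge0$. Put $[a]_x=(x^a-x^{-a})/(x-x^{-1})$. By \cite{Don}, $t_a(x)=[a+1]_x$ for $a<p-1$, and
\[
t_{p-1+pb}(x)=[p]_x\,t_b(x^p),\qquad t_{p-1+c+pb}(x)=[p]_x(x^c+x^{-c})\,t_b(x^p)\quad(0<c<p).
\]
The numbers $[a+1]_x$ are positive. If $i=1$, then $[p]_x=0$. If $i\ge2$, then $[p]_x$ and $x^c+x^{-c}$ are positive, and we conclude by induction on $i$.

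For uniqueness, apply Lemma \ref{l:layers}(b) and \eqref{e:shift} repeatedly. For any $k_1,\dots,k_s$ we see that $\vp$ determines the union of the multisets $\alpha_r^{e^s}\Sigma_{L'_r}$ over those $r$ for which $L_r=(k_1,\dots,k_s,L'_r)$. Only finitely many $\alpha_r$ equal a given number. Taking $s$ large, we recover the multiplicity of each pair. Then $\vp(p_1)$ determines $\gamma$.
\end{proof}

\section{The Murnaghan--Nakayama rule on the abacus}\label{s:abacus}

\subsection{Runner operators}
We use the infinite wedge model of $\Lambda$; see \cite{MJD}. A partition $\la$ and a \emph{charge} $c\in\Z$ give the set of \emph{beads} $S=\{\la_i-i+c:i\ge1\}$. We write $s_S=s_\la$, and identify it with the wedge of basis vectors $v_i$, $i\in S$, in decreasing order. Unitriangular $\Z\times\Z$ matrices act on wedges through their minors. Let $t$ be the shift $v_i\mapsto v_{i+1}$. By the Pieri rules, $(1-zt)^{-1}$ acts as multiplication by $H[zX]$, and $1-zt^{-1}$ acts as the substitution $X\mapsto X-z$.

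The integer $er-k$, with $1\le k\le e$, is said to lie in \emph{row} $r$ on \emph{runner} $k$. We also denote this position by $(r,k)$. The sets of beads of $e$-cores, simply called \emph{cores}, are
\[
S(n)=\{er-k:\ 1\le k\le e,\ r\le n_k\},\qquad n\in\Z^e,
\]
and $S(n)$ has charge $\sum n_k$. Let $F_k$ be the sum of all ways of moving one bead on runner $k$ from its position $i$ to an empty position $i+1$. This adds a box of a fixed residue. So $F_k$ preserves $\Gamma_+$, and $\sum_kF_k$ is multiplication by $p_1$. Put $F_k^{(w)}=F_k^w/w!$.

Let $\BB=\Lambda^{\otimes e}$, with alphabets $X_1,\dots,X_e$. It acts on wedges: $p_j[X_k]$ is the derivation that sends $v_i$ to $v_{i+ej}$ if $i$ is on runner $k$, and to $0$ otherwise. The Murnaghan--Nakayama rule says that
\begin{equation}\label{e:MN}
p_j[X_1]+\dots+p_j[X_e]\quad\text{acts as multiplication by }p_{ej}.
\end{equation}
If $S$ is a core, then $\prod_ks_{\nu^{(k)}}[X_k]\,s_S$ is the wedge obtained by raising the $i$-th highest bead of runner $k$ by $\nu^{(k)}_i$ rows, without reordering the factors. It equals $\pm s_\la$, where $\la$ has core $S$ and quotient $(\nu^{(1)},\dots,\nu^{(e)})$.

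The \emph{depth} of $S(n)$ is $\min_{k<e}(n_k-n_{k+1})$. A statement holds \emph{for deep cores} if it holds once the depth exceeds a constant depending only on $e$ and the degrees of the elements of $\BB$ involved. These are the Rouquier cores. For deep cores the partition $\la$ above is \emph{justified}: in each row its beads occupy the runners $1,\dots,j$ for some $j\ge0$. A bead near the top of runner $k$ then passes $k-1$ beads of other runners whenever it rises by one row. So the sign above is $\prod_k\ep_k^{|\nu^{(k)}|}$.

For homogeneous $u\in\Lambda$ and $1\le k\le e$ we write
\[
u[Z_k]=\ep_k^{\deg u}\,u[X_k-X_{k+1}],\qquad X_{e+1}=0 .
\]

\subsection{Projective characters in Rouquier blocks}
The next computation goes back to \cite{CT,LM}.

\begin{lem}\label{l:div}
Let $k<e$, $w\ge1$ and $u\in\BB$. For deep cores $S$,
\[
e_w[Z_k]\,u\,s_S=F_{k+1}^{(w)}\big(F_k^{(w)}\cdots F_2^{(w)}\big)\big(F_{k+2}^{(w)}\cdots F_e^{(w)}\big)F_1^{(w)}\,u\,s_S .
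\]
The first bracket is empty if $k=1$, and the second if $k=e-1$.
\end{lem}
\begin{proof}
Start from a justified configuration occurring in $u\,s_S$. The operator $F_1^{(w)}$ chooses a set $R$ of $w$ rows and moves $(r,1)$ to $(r+1,e)$ for $r\in R$. The two brackets are forced to push these beads to runner $k+1$ and the vacated places to runner $k$. The net effect is to move $(r,k)$ to $(r+1,k+1)$ for $r\in R$. This is possible exactly when the former positions were occupied and the latter were empty.

Let $[r,r']$ be a maximal interval of $R$. Now $F_{k+1}$ can act in the rows $r+1,\dots,r'$. It can act in row $r'+1$ if $(r'+1,k)$ was empty, and in row $r$ if $(r,k+1)$ was occupied. For deep cores these two possibilities exclude each other. Since $w$ moves are needed, every interval must have one of them, and all available moves are made. Intervals of the first kind add a vertical strip to $\nu^{(k)}$. Those of the second kind add a horizontal strip to $\nu^{(k+1)}$. Every pair of strips of total size $w$ arises once. This is the action of $\sum_{a+b=w}\ep_k^ae_a[X_k]\,\ep_{k+1}^bh_b[X_{k+1}]=e_w[Z_k]$.
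\end{proof}

Part (b) of the following lemma is a case of Turner's results \cite{Tur}. We include a direct proof.

\begin{lem}\label{l:rock}
Let $\nu\vdash w$. The following hold for deep cores $S$.
\begin{enumerate}
\item[(a)] In case \textup{(H)}, $s_\nu[Z_k]s_S\in\Gamma_+$ for every $k<e$.
\item[(b)] In case \textup{(S)}, $T_\nu[Z_1]s_S\in\Gamma_+$.
\item[(c)] In case \textup{(S)}, $T_\nu[Z_e]s_S$ is one of the $T_\la$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $s_\nu[Z_k]s_S=\sum c^\nu_{\alpha\beta}s_{\la(\alpha,\beta)}$, where $\la(\alpha,\beta)$ has quotient $\alpha$ on runner $k$, $\beta'$ on runner $k+1$, and $\varnothing$ elsewhere. This sum is a canonical basis vector, specialized at $1$, by \cite{CT,LM}. It is one of the $P_D$ by Ariki's theorem \cite{Ari}.

(b) Let $\kappa$ be the partition of $S$. Its first $w$ rows satisfy the hypothesis of (T3), and $s_\mu[X_1]s_S=s_{\kappa+p\mu}$ for $\mu\vdash w$. By Lemma \ref{l:div}, $e_{\nu'}[Z_1]s_S\in\Gamma_+$. The partition $\kappa+p\nu$ is maximal for dominance in its Schur expansion, because terms involving runner $2$ have fewer boxes in the first $w$ rows. By (T1), $T_{\kappa+p\nu}$ is one of the $P_D$ occurring in this element. Hence $T_{\kappa+p\nu}=u\,s_S$, where $u\in\BB$ involves only $X_1$ and $X_2$.

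Elements of $\Gamma$ are killed by all $p_{ej}^\perp$. By the adjoint of \eqref{e:MN}, $u$ is killed by all $p_j^\perp[X_1]+p_j^\perp[X_2]$. So $u=u_0[X_1-X_2]$ for some $u_0\in\Lambda$. Setting $X_2=0$ and using (T3) gives $u_0=T_\nu$.

(c) For $\mu\vdash w$ write $s_\mu[Z_e]s_S=s_{\la(\mu)}$. Conjugation reverses the abacus, so $\kappa'$ is a deep core and $\la(\mu)'=\kappa'+p\mu'$. Suppose $[\Delta(\sigma):\mathsf L(\kappa'+p\nu')]\ne0$. Then $\sigma$ has core $\kappa'$ and dominates $\kappa'+p\nu'$. Thus it differs from $\kappa'$ only in the first $w$ rows, and so $\sigma=\kappa'+p\mu'$ for some $\mu\vdash w$. Now (T2) and (T3) give $T_{\la(\nu)}=\sum_\mu\langle T_\nu,s_\mu\rangle s_{\la(\mu)}$.
\end{proof}

\subsection{Multiplication along a string}
For $1\le k<e$ put
\[
G_k(x)=\frac{1-\ep_kx^e}{\prod_{\xi\in\Sigma_k}(1-\xi x)}=\prod_{\xi\in\Sigma_{e-k}}(1+\xi x).
\]
This is a palindromic polynomial of degree $e-k$. Let $U_k(z)$ be the matrix that sends $v_i$ to $G_k(zt)v_i$ if $i$ is on one of the runners $1,\dots,k$, and fixes the other $v_i$.

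\begin{lem}\label{l:U}
\textup{(a)} $U_k(z)$ acts as a finite product of operators $\exp(czF_i)$, with $c\in\C$ independent of $z$. For a justified core $S$, the coefficients of $U_1(z)s_S$ lie in $\Gamma_+$.

\textup{(b)} Fix $N$. For deep cores $S$,
\[
U_k(z)s_S\equiv\prod_{\xi\in\Sigma_k}H[\xi zX]\cdot\Big(\prod_{j\le k}H[\ep_kz^eX_j]^{-1}s_S\Big)\pmod{z^N},
\]
where $\xi z$ and $\ep_kz^e$ are treated as scalars.

\textup{(c)} Let $S$ be a justified core, and let $S^+$ be the core with one more bead on each of the runners $1,\dots,k$. For $z\ne0$, $U_k(z)s_S$ is a nonzero multiple of $G_k(z^{-1}t^{-1})s_{S^+}$.
\end{lem}
\begin{proof}
(a) The matrix $U_k(1)$ is block diagonal, with equal unitriangular blocks on the intervals $[er-k,er-k+e-1]$. A unitriangular block is a product of elementary matrices for adjacent indices, and these act as $\exp(cF_i)$. Conjugation by the grading inserts $z$.

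For $k=1$, compare with $U'=\exp(zF_3)\cdots\exp(zF_e)\exp(zF_1)$, which has only its last factor if $e=2$. The corresponding matrix agrees with $U_1(z)$ on runner $1$. So $U'^{-1}U_1(z)$ only raises beads within their rows, and it fixes justified wedges. Hence $U_1(z)s_S=U's_S$.

(b) We have $\prod_{\xi\in\Sigma_k}(1-\xi zt)\,U_k(z)=M_2M_1$. Here $M_1$ is $1-\ep_kz^et^e$ on the runners $1,\dots,k$ and the identity elsewhere. The matrix $M_2$ is the identity on these runners and $\prod_\xi(1-\xi zt)$ elsewhere. Now $M_1$ acts as $\prod_{j\le k}H[\ep_kz^eX_j]^{-1}$. Modulo $z^N$, all wedges in $M_1s_S$ are justified. They are fixed by $M_2$, which only raises beads within their rows.

(c) Let $V_S$ be the space of possibly infinite combinations of the $v_i$ with $i\in S$. We claim that
\[
U_k(z)V_S\subset t^{-k}G_k(z^{-1}t^{-1})V_{S^+}.
\]
Let $i\in S$. If $i$ is on a runner $\le k$, then $G_k(zt)v_i$ is a multiple of $t^{-k}G_k(z^{-1}t^{-1})v_{i+e}$, and $i+e\in S^+$. Otherwise $i,\dots,i+k$ lie in one row, hence in $S$. Since $S$ is stable under subtracting $e$,
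\[
G_k(z^{-1}t^{-1})^{-1}t^kv_i=(1-\ep_kz^{-e}t^{-e})^{-1}\prod_{\xi\in\Sigma_k}(1-\xi z^{-1}t^{-1})\,v_{i+k}\in V_S\subset V_{S^+}.
\]
This proves the claim. Both spaces contain all combinations of the $v_i$ with $i$ very negative, and they have the same finite dimension modulo these. So they are equal, and their wedges are proportional.
\end{proof}

\subsection{A zero-free sector}
The next proof uses the classical fact that totally nonnegative matrices diminish sign changes. Related statements on periodic matrices and on zero-free sectors appear in \cite{LP,HKK}.

\begin{lem}\label{l:sector}
Let $\vp:\Lambda\to\R$ be a homomorphism with $\vp(s_\kappa)>0$ for every $e$-core $\kappa$. Then $\vp\big(G_k(z^{-1}t^{-1})s_S\big)\ne0$ for every core $S$, every $k<e$, and every $z\neq0$ with $|\arg z|<\pi/e$.
\end{lem}
\begin{proof}
Put $f(x)=\sum_j\vp(h_j)x^j$ and $\tau(S)=\vp(s_S)$. Say that a Laurent series \emph{avoids} $S$ if it has no term $x^i$ with $i\in S$. Let $S$ have charge $c$. By the Jacobi--Trudi formula, $\tau(S)$ is the determinant of the coefficients of $x^i$, $i\in S$, in the series $x^jf$, $j<c$. So $\tau(S)=0$ exactly when $Rf$ avoids $S$ for some nonzero Laurent polynomial $R$ of degree $<c$. For a core $S$ there is therefore a unique monic Laurent polynomial $R_S$ of degree $c$ such that $R_Sf$ avoids $S$. Cramer's rule gives
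\begin{equation}\label{e:cramer}
[x^a](R_Sf)=(-1)^{\#\{i\in S:\,i>a\}}\,\tau(S\cup\{a\})/\tau(S)\qquad(a\notin S).
\end{equation}

For $\sigma$ in the affine symmetric group of period $e$, the set $S_i=\sigma(\Z_{<i})$ is a core of charge $i$. Put $R^\sigma_i=R_{S_i}$. Then $R^\sigma_{i+e}=x^eR_i^\sigma$ and $R^{\mathrm{id}}_i=x^i$. Suppose $\sigma(i)<\sigma(i+1)$, and let $\sigma'$ be obtained by exchanging these two values periodically. Only the $S_j$ with $j\equiv i+1$ change, and $S'_{i+1}=S_i\cup\{\sigma(i+1)\}$. Apply \eqref{e:cramer} to $S_i$ and $S_{i+1}$ with $a=\sigma(i+1)$. The two signs agree, so
\begin{equation}\label{e:rec}
R^{\sigma'}_{i+1}=R^\sigma_{i+1}-\varrho R^\sigma_i,\qquad \varrho=\frac{\tau(S_i)\tau(S_{i+2})}{\tau(S_{i+1})\tau(S'_{i+1})}>0 .
\end{equation}
Every $\sigma$ is reached from the identity by finitely many such steps.

Now suppose the lemma fails. We may assume that $S$ has charge $0$, so $S=\sigma(\Z_{<0})$ for some $\sigma$. The vanishing number is the determinant above for the series $G_k(x/z)f(x)$. Put $l=e-k$. Then some nonzero multiple $R$ of $G_k(x/z)$ has degree $<l$ and is such that $Rf$ avoids $S$. This $R$ is a combination of $R_0^\sigma,\dots,R_{l-1}^\sigma$. It vanishes at $-x_1,\dots,-x_l$, where $\{x_j\}=z\Sigma_l$. So the matrix $(R_i^\sigma(-x_j))$ is singular, and there is a nonzero vector $(c_j)$ with $\sum_jc_jR_i^\sigma(-x_j)=0$ for $0\le i<l$. Consider the real sequence
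\[
y_i^\sigma=(-1)^i\operatorname{Re}\sum_jc_jR^\sigma_i(-x_j)\qquad(i\in\Z).
\]
The $x_j^e$ are all equal, so this sequence has $l$ consecutive zeros in every period. After rescaling $(c_j)$, we may assume that $y^{\mathrm{id}}$ is not identically zero.

Let $\mathrm{var}_N(y)$ be the largest number of sign changes of $y_0,\dots,y_N$ when arbitrary signs are given to the zeros. Then $\mathrm{var}_N(y^\sigma)\ge lN/e-O(1)$.

Replacing one term $y_{i+1}$ by $y_{i+1}+\varrho y_i$, with $\varrho>0$ and $0\le i<N$, does not increase $\mathrm{var}_N$. To see this, take a choice of signs for the new sequence. If the signs at $i$ and $i+1$ differ, it is also valid for the old sequence. If they agree, reversing the sign at $i+1$ does not lower the count. So \eqref{e:rec} gives $\mathrm{var}_N(y^\sigma)\le\mathrm{var}_N(y^{\mathrm{id}})+O(1)$.

Finally, $y_i^{\mathrm{id}}=|z|^iY(i)$, where $Y$ is a nonzero real trigonometric sum. Its frequencies $\pm\arg x_j$ lie in $[-\vartheta,\vartheta]$ for some $\vartheta<l\pi/e$. Such a sum has at most $\vartheta N/\pi+O(1)$ zeros in $[0,N]$, counted with multiplicity \cite[III.206.2]{PS}. This number bounds $\mathrm{var}_N(y^{\mathrm{id}})$. We get a contradiction for large $N$.
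\end{proof}

\section{The modular Thoma theorem}\label{s:main}

In the first two subsections, $\vp_0:\Lambda\to\R$ is a homomorphism which is nonnegative on $\Gamma_+$. Every positive specialization extends to such a homomorphism. We fix $\theta>0$ and put $\vp=\vp_0+\pi_\theta$ and $\tau(S)=\vp(s_S)$.

\subsection{A limit along deep cores}
Let $S$ be a core with $N$ boxes and hook product $\Pi$. The formula $\vp=\vp_0\circ\exp(\theta p_1^\perp)$ and (P1), (P2) give
\begin{equation}\label{e:tau}
\theta^N/\Pi\le\tau(S)\le\vp(p_1)^N\,\Pi/N! .
\end{equation}
So we may define a linear form on $\BB$ by $\psi_S(u)=\vp(u\,s_S)/\tau(S)$. The words of length $r$ in the $F_i$ add up to multiplication by $p_1^r$. Hence
\begin{equation}\label{e:word}
0\le\vp(F_{i_1}\cdots F_{i_r}s_S)\le\vp(p_1)^r\tau(S).
\end{equation}
By Lemma \ref{l:div}, for $k_i<e$ and deep cores,
\begin{equation}\label{e:bound}
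0\le\psi_S\Big(\prod_ie_{w_i}[Z_{k_i}]\Big)\le\prod_i\frac{\vp(p_1)^{ew_i}}{(w_i!)^e}.
\end{equation}
By \eqref{e:MN} we also have
\begin{equation}\label{e:total}
\psi_S\Big(u\sum_kp_j[X_k]\Big)=\vp(p_{ej})\,\psi_S(u).
\end{equation}
The elements $e_w[Z_k]$ with $k<e$ and $\sum_kp_j[X_k]$ generate $\BB$. So for each $u\in\BB$ the numbers $\psi_S(u)$ are bounded as $S$ runs over the deep cores.

\begin{prop}\label{p:limit}
There is a sequence of cores, with depth tending to infinity, along which $\psi_S$ converges pointwise to an algebra homomorphism $\psi:\BB\to\R$.
\end{prop}
\beg{proof}
\emph{Step 1: choice of the cores.} Let $n$ run over the vectors in $\Z^e$ with sum $0$, and put $\ell(n)=\log\tau(S(n))$. The core $S(n)$ has $\frac e2|n|^2+O(|n|)$ boxes, and its hook lengths are $O(|n|)$. So \eqref{e:tau} gives
\begin{equation}\label{e:asym}
\ell(n)=-\tfrac e2|n|^2\log|n|+O(|n|^2).
\end{equation}
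Fix $K>0$ and a unit vector $\omega$ with sum $0$ and $\omega_1>\dots>\omega_e$. For $M>0$, let $n$ maximize
\[
\ell(n)+K|n|^2+M\langle n,\omega\rangle,
\]
and put $r=|n|$. The sum of the first two terms is bounded above, so $r\to\infty$ as $M\to\infty$. Comparison with the point $0$ gives $M\ge c\,r\log r$ for large $M$, with $c>0$. Comparison with a lattice point nearest to $r\omega$ gives, by \eqref{e:asym},
\[
M\big(r-\langle n,\omega\rangle-O(1)\big)\le O(r^2).
\]
Thus $n/r\to\omega$, and the depth of $S(n)$ exceeds $K$ when $M$ is large.

Let $\beta_1,\dots,\beta_s$ be roots of type $A_{e-1}$ with sum $0$. Compare $n$ with each $n+\beta_i$ and add the inequalities. The linear terms cancel, leaving
\begin{equation}\label{e:cycle}
\prod_{i=1}^s\frac{\tau(S(n+\beta_i))}{\tau(S(n))}\le\exp(-2Ks).
\end{equation}
Choose such a core for each $K=1,2,\dots$. Along a subsequence, $\psi_S$ converges to a linear form $\psi$ with $\psi(1)=1$.

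\emph{Step 2: the runners become independent.} Fix $u_k=s_{\nu^{(k)}}[X_k]$ for $1\le k\le e$. Up to a sign depending only on $\nu^{(k)}$, the operator $u_k$ replaces certain beads of $S$ on runner $k$ by empty positions of that runner. These positions do not depend on $S$ when measured from the top of the runner. List all the replacements as $a_i\mapsto a_i'$. Let $C_{ij}\tau(S)$ be the value of $\vp$ on the wedge obtained from $s_S$ by putting $v_{a'_j}$ in the place of $v_{a_i}$. The values of $\vp$ on wedges are the maximal minors of one matrix. So Cramer's rule gives
\[
\psi_S(u_1\cdots u_e)=\pm\det(C_{ij}).
\]
The terms of the determinant that preserve the runners add up to $\prod_k\psi_S(u_k)$.

Suppose $a_i$ and $a'_j$ lie on different runners. The corresponding wedge is $\pm u\,s_{S(n+\beta)}$, where $u\in\BB$ is fixed and the root $\beta$ records the two runners. Hence $C_{ij}=O\big(\tau(S(n+\beta))/\tau(S(n))\big)$. The entries within a runner are bounded. In each term of the determinant the roots add up to $0$. By \eqref{e:cycle}, all remaining terms tend to $0$. Thus $\psi(u_1\cdots u_e)=\prod_k\psi(u_k)$.

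\emph{Step 3: multiplicativity.} If $u$ involves only $X_i$, then Step 2 and \eqref{e:total} give
\[
\psi(p_j[X_i]\,u)=\Big(\vp(p_{ej})-\sum_{k\ne i}\psi(p_j[X_k])\Big)\psi(u).
\]
So $\psi$ is multiplicative on each tensor factor, and hence on $\BB$.
\end{proof}

\subsection{The layers of a positive specialization}
Fix $\psi$ as in Proposition \ref{p:limit}.

\begin{prop}\label{p:layers}
There are absolutely summable multisets $B_1,\dots,B_{e-1}$ in $\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] $\psi(u[Z_k])=u(B_k)$ for all homogeneous $u\in\Lambda$.
\item[(b)] The multiset $A=\bigsqcup_{k<e}\Sigma_kB_k^{1/e}$ is square-summable, and $\vp_0(p_j)=p_j(A)$ for all $j\ge2$ with $e\nmid j$.
\item[(c)] Let $A'$ be obtained from $A$ by replacing each set $\Sigma_kb^{1/e}$ by its complement in its fibre. There is an entire function $E(z)=1+\vp(p_1)z+\cdots$ of exponential type, with nonnegative coefficients, whose zeros are the reciprocals of the elements of $A'$.
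\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{e:bound}, $\sum_w\psi(e_w[Z_k])y^w$ is entire of order at most $1/e$ and has nonnegative coefficients. By Hadamard's theorem it equals $\prod_{b\in B_k}(1+by)$, where $B_k\subset\Omega$ and $\sum|b|^s<\infty$ for all $s>1/e$. This proves (a) and the summability claims.

Define the real formal series $f(z)=\vp(H[zX])$ and $\eta_k(y)=\psi(H[yX_k])$. Then
\begin{equation}\label{e:eta}
\frac{\eta_k(y)}{\eta_{k+1}(y)}=\prod_{b\in B_k}\frac1{1-\ep_kby}.
\end{equation}
For $1\le k\le e$ put
\[
E_k(z)=\prod_{\xi\in\Sigma_k}f(\xi z)\Big/\prod_{j\le k}\eta_j(\ep_kz^e).
\]
By \eqref{e:total}, $E_e=1$. Let $k<e$. By Lemma \ref{l:U}(b), $E_k$ is the coefficientwise limit of the polynomials $\vp(U_k(z)s_S)/\tau(S)$. By Lemma \ref{l:U}(a) and \eqref{e:word}, these polynomials are bounded by $\exp(c|z|)$ with $c$ independent of $S$. So they converge locally uniformly, and $E_k$ is entire of exponential type. By Lemmas \ref{l:U}(c) and \ref{l:sector} and Hurwitz's theorem,
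\begin{equation}\label{e:nonzero}
E_k(z)\ne0\qquad\text{for }|\arg z|<\pi/e .
\end{equation}
Moreover, $E_1$ has nonnegative coefficients by Lemma \ref{l:U}(a).

Put $\tilde f(z)=f(z)/\eta_e(z^e)$ and $\tilde\eta_j=\eta_j/\eta_e$. The formula for $E_k$ holds equally with $\tilde f$ and $\tilde\eta_j$. The $\tilde\eta_j$ are meromorphic by \eqref{e:eta}, and hence so is $\tilde f(z)=E_1(z)\tilde\eta_1(z^e)$.

Fix a fibre $a_1,\dots,a_e$ over $y$, numbered as in \eqref{e:fibre}. Let $o_j\in\Z$ be the order of the pole of $\tilde f$ at $1/a_j$, and $m_j$ that of $\tilde\eta_j$ at $1/y$. By \eqref{e:eta} and \eqref{e:fibre}, $m_j$ is the multiplicity of $a_j$ in $A$. If $\ep_ky\in\Omega$, then \eqref{e:nonzero} at $z=(\ep_ky)^{-1/e}$ gives
\begin{equation}\label{e:orders}
o_1+\dots+o_k=m_1+\dots+m_k .
\end{equation}
This equality also holds for $k=0$ and $k=e$. In the remaining case $\ep_ky<0$, and \eqref{e:orders} is known for $k-1$ and $k+1$. Here $m_k=m_{k+1}$ because $B_k\subset\Omega$. Also $o_k=o_{k+1}$, because $\tilde f$ is real and $a_{k+1}=\overline{a_k}$. So \eqref{e:orders} holds for all $k$, and $o_j=m_j$.

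It follows that the zeros of $E_1(z)=\tilde f(z)/\tilde\eta_1(z^e)$ are the reciprocals of the elements of $A'$. This proves (c) with $E=E_1$. For $j\ge2$ with $e\nmid j$, compare the coefficients of $z^j$ in $\log E_1$ given by its definition and by its Hadamard factorization. We get $\vp_0(p_j)=-p_j(A')=p_j(A)$, which is (b).
\end{proof}

By Lemma \ref{l:layers}, the $B_k$ depend only on the restriction of $\vp_0$ to $\Gamma$. In particular they do not depend on $\theta$ or $\psi$. We call them the \emph{layers} of this positive specialization.

\begin{prop}\label{p:pos}
In case \textup{(H)} the layers consist of positive real numbers. In case \textup{(S)} they are tilting-positive.
\end{prop}
\begin{proof}
In case (H), Lemma \ref{l:rock}(a) and Proposition \ref{p:layers}(a) give $s_\nu(B_k)\ge0$ for all $\nu$. So $(e_w(B_k))_w$ is a totally nonnegative sequence. By \cite{ASW}, the zeros of its generating function are negative real numbers.

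In case (S), Lemma \ref{l:rock}(b) shows in the same way that the first layer of every positive specialization is tilting-positive. For $k,l<p$ and $p\nmid j$ we have the truncated Clebsch--Gordan identity
\begin{equation}\label{e:CG}
p_j(\Sigma_k)\,p_j(\Sigma_l)=\sum_mp_j(\Sigma_m),
\end{equation}
where $m$ runs from $|k-l|+1$ to $\min(k+l-1,\,2p-1-k-l)$ in steps of $2$. The value $m=1$ occurs exactly when $k=l$. By Lemma \ref{l:layers}, $B_l$ is therefore the first layer of the product of $\vp_0$ with evaluation at $\Sigma_l$. This product is a positive specialization.
\end{proof}

\subsection{The recursion in characteristic $p$}

\begin{prop}\label{p:tilt}
In case \textup{(S)}, every tilting-positive multiset $C$ is a union of multisets $\alpha\Sigma_L$ with $\alpha>0$. Here the first entry of $L$ may equal $p$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{e:step}
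C=\bigsqcup_{k=1}^p\Sigma_kB_k^{1/p}\qquad\text{with all $B_k$ tilting-positive.}
\end{equation}
Let $\vp_0$ be evaluation at $C$, and define $\vp$ and $\psi$ as before. By (T1), $\vp_0$ and $\vp$ are nonnegative on all $T_\la$. The layers $B_1,\dots,B_{p-1}$ are tilting-positive by Proposition \ref{p:pos}. By Lemma \ref{l:layers}, $C$ is the union of $A$ and some full fibres. Write these fibres as $\{a:a^p=\ep_pb\}$, with $b$ running over a multiset $B_p$. Since $\sum_kX_k=\sum_kk(X_k-X_{k+1})$, equation \eqref{e:total} gives
\[
\sum_{k=1}^pk\,\ep_k^j\,\psi(p_j[Z_k])=p_{pj}(C)=\sum_{k=1}^pk\,\ep_k^j\,p_j(B_k)\qquad(j\ge1).
\]
The terms with $k<p$ agree, so $\psi(u[Z_p])=u(B_p)$ for all $u$. By Lemma \ref{l:rock}(c), $B_p$ is tilting-positive. In particular $B_p\subset\Omega$, and \eqref{e:step} follows.

Iterate \eqref{e:step} $s$ times. This decomposes $C$ into pieces
\[
x\,\Sigma_{(k_1,\dots,k_s,1,1,\dots)},\qquad|\arg x|<\pi/p^s .
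\]
Each piece at stage $s+1$ is the union of $k_{s+1}$ pieces at stage $s$. If $k_{s+1}=1$, the number $x$ is unchanged. Only finitely many elements of $C$ lie on a given circle about the origin. So the number of pieces on this circle is eventually constant. From then on $k_{s+1}=1$ for all its pieces, and each $x$ stays fixed. Hence $\arg x=0$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{t:main}
In cases \textup{(H)} and \textup{(S)}, the positive specializations are exactly those of the form \eqref{e:list}, and their parameters are unique.
\end{thm}
\begin{proof}
By Proposition \ref{p:exist}, it remains to show that a positive specialization $\vp_0$ has this form. Propositions \ref{p:pos} and \ref{p:tilt} and \eqref{e:shift} give $A=\bigsqcup_r\alpha_r\Sigma_{L_r}$, with $\alpha_r>0$ and $L_r$ admissible. So \eqref{e:list} holds for $j\ge2$.

The elements of a fibre add up to $0$. Hence the elements of $A'$ of modulus $\alpha$ add up to $-\sum_{\alpha_r=\alpha}\alpha_rd(L_r)$. By Lindel\"of's theorem \cite[2.10.1]{Boa}, the sums $\sum_{|z_n|\le\rho}1/z_n$ over the nonzero zeros of an entire function of exponential type are bounded in $\rho$. Applying this to $E$ gives $\sum_r\alpha_rd(L_r)<\infty$. By \eqref{e:size}, $A$ and hence $A'$ are absolutely summable. Therefore
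\[
E(z)=\exp\big((\gamma+\theta)z\big)\prod_{a\in A'}(1-az),\qquad\gamma=\vp_0(p_1)-\sum_r\alpha_rd(L_r).
\]
The product is at most $\exp(o(|z|))$ in modulus, while $E(z)\ge1$ for $z>0$. So $\gamma+\theta\ge0$. This holds for every $\theta>0$, whence $\gamma\ge0$.
\end{proof}

Theorem \ref{t:A} now follows from Lemma \ref{l:ring}.

\begin{exmp}
The sequences $(1,1,\dots)$ and $(p-1,1,1,\dots)$ give $d_j=1$ and $d_j=(-1)^{j-1}$. They account for the two sums in \eqref{e:thoma}. For $p=2$, take the single pair $\alpha=1/\sqrt2$, $L=(1,2,1,1,\dots)$. The value on a cycle of odd length $j$ is then $2^{1-j/2}\cos(j\pi/4)$, which is $-1/2$ for $j=3$. By contrast, \eqref{e:thoma} is nonnegative for odd $j$.
\end{exmp}

\section{Application I: cyclotomic Hecke algebras}\label{s:cyc}

Keep the assumptions of Theorem \ref{t:B}. Shoji's presentation and standard elements are available at these parameters \cite{SS}. Let $\chi^{\boldsymbol\la}$ be the character of a Specht module. The Frobenius formula \cite[Theorem 6.14]{Sho}, on which the rule of \cite{JL} is based, reads
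\begin{equation}\label{e:Frob}
\sum_{\boldsymbol\la}\chi^{\boldsymbol\la}(g(\boldsymbol\mu))\prod_{s}s_{\la^{(s)}}[X^{(s)}]=\prod_{r,j}q^{(r)}_{\mu^{(r)}_j}.
\end{equation}
Here, with $\mathsf Q_s(z)=H[qzX^{(s)}]/H[q^{-1}zX^{(s)}]$,
\[
(q-q^{-1})\sum_{n\ge1}q_n^{(r)}z^n=\sum_su_s^r\,\mathsf Q_1(z)\cdots\mathsf Q_{s-1}(z)\big(\mathsf Q_s(z)-1\big).
\]
In this normalization a cycle in the $r$-th component of $\boldsymbol\mu$ carries the $r$-th power of Shoji's generator $\xi$.

\begin{proof}[Proof of Theorem \ref{t:B}]
By \cite{DM}, $\HH_{m,n}(q,\mathbf u)$ is Morita equivalent to the sum of the algebras $\HH_{n_1}\otimes\dots\otimes\HH_{n_m}$ with $\sum n_s=n$, compatibly with Specht modules. So its indecomposable projective characters are the products $\prod_sP_{D_s}[X^{(s)}]$. Restriction of a Specht module removes a box from any one component. The proof of Lemma \ref{l:ring} therefore applies to $\Gamma^{\otimes m}$, with $\sum_sp_1[X^{(s)}]$ in place of $p_1$. It identifies the indecomposable Brauer characters with the $m$-tuples of positive specializations $\vp_s$ such that $\sum_s\vp_s(p_1)=1$. These are listed in Theorem \ref{t:main}.

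The value on $g(\boldsymbol\mu)$ is obtained by applying $\vp_1\otimes\dots\otimes\vp_m$ to \eqref{e:Frob}. Finally $\vp_s(\mathsf Q_s)=Q_s$, because $\Sigma_k=\{q^{k-1},q^{k-3},\dots,q^{1-k}\}$ and so
\[
\prod_{\xi\in\Sigma_k}\frac{1-q^{-1}\xi\alpha z}{1-q\xi\alpha z}=\frac{1-q^{-k}\alpha z}{1-q^k\alpha z}.\qedhere
\]
\end{proof}

\begin{rem}
The normalized permutation super characters in the Regev-type formula of \cite{JL} specialize to the following points of our list: all $\gamma_s$ vanish, only $k=1$ and $k=e-1$ occur, and the nonzero $\alpha_{s,k,i}$ are equal. For $m=1$, $\gamma_1=0$ and a single nonzero $\alpha_{1,k,1}$, we recover Wenzl's Markov traces \cite{Wen}.
\end{rem}

\section{Application II: growth in symmetric tensor categories}\label{s:tensor}

We are in case (S). Call the pairs $(\alpha_r,L_r)$ in \eqref{e:list} the \emph{terms} of a positive specialization, and call a term \emph{trivial} if $L_r=(1,1,\dots)$. By uniqueness, the terms of a sum are the terms of the summands taken together.

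\begin{lem}\label{l:square}
If a positive specialization $\vp$ has $M$ terms with the same $L$, then $\vp\cdot\vp$ has at least $M^2$ trivial terms.
\end{lem}
\begin{proof}
It suffices to show that $p_j\mapsto d_j(L)^2-1$ is a positive specialization. Since sums and products preserve positivity, we may treat a single string $\Sigma_k^{(i)}$. For $i=1$ use \eqref{e:CG}. For $i\ge2$ put $x=\exp(j\pi\ii/p^i)$, and use
\[
[k]_x^2=[1]_x+[3]_x+\dots+[2k-1]_x,\qquad[p+c]_x=[p-c]_x+[c]_x[2]_{x^p}\quad(0<c<p).
\]
Each bracket on the right of the second identity is the $j$-th power sum of a string.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Each assertion involves finitely many objects. So we may assume that there is an object $Y$ such that every simple object is a composition factor of a tensor power of $Y$. Let $\mathrm{Gr}$ be the Grothendieck ring, with real coefficients.

\emph{Step 1: a positive homomorphism.} Fix $\rho>\gd(Y)$. Let $\mathcal K$ be the set of linear forms $\omega$ on $\mathrm{Gr}$ with $\omega(1)=1$, $\omega(U)\ge0$ and $\omega(YU)\le\rho\,\omega(U)$ for all simple $U$. It is convex and compact for pointwise convergence. It is nonempty, since it contains a multiple of $Z\mapsto\sum_n\rho^{-n}\len(Z\otimes Y^{\otimes n})$.

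For a simple $U$, the map $\omega\mapsto\omega((1+U)\,\cdot\,)/\omega(1+U)$ has a fixed point in $\mathcal K$, by the Schauder--Tychonoff theorem. So for some $c$ the set $\{\omega\in\mathcal K:\omega(U\,\cdot\,)=c\,\omega\}$ is nonempty. It is again compact and convex, and it is stable under the maps attached to the other simple objects. Treating the countably many simple objects in turn gives a ring homomorphism $\omega\in\mathcal K$. As $\omega(Z)\omega(Z^*)\ge1$, we have $\omega(Z)>0$ for every $Z\ne0$.

\emph{Step 2: specializations.} For a simple $\Sy_n$-module $D$, let $X_D$ be the image in $X^{\otimes n}$ of a primitive idempotent belonging to $D$. Put $\vp_X(P_D)=\omega(X_D)$. Induction of projective modules corresponds to the tensor product of these images. So $\vp_X$ is a positive specialization.

For $p\nmid j$, the coefficient of $P_D$ in $p_j$ is the Brauer character of $D$ at a $j$-cycle. Hence $\vp_X(p_j)$ is $\omega$ applied to the Brauer trace of a $j$-cycle on $X^{\otimes j}$. This trace is the sum of the classes of the eigenobjects, weighted by the complex lifts of the eigenvalues. It is multiplicative in $X$. It is also additive on short exact sequences, because the cycle permutes the mixed terms of the associated graded object without fixing any of them. Thus
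\begin{equation}\label{e:addmult}
\vp_{X\otimes X'}=\vp_X\cdot\vp_{X'},\qquad\vp_X=\vp_{X'}+\vp_{X''}\quad\text{for }0\to X'\to X\to X''\to0.
\end{equation}

\emph{Step 3: finiteness.} The partition $\kappa_M=(p-1)\cdot(M,M-1,\dots,1)$ is a $p$-core. It has $N=(p-1)M(M+1)/2$ boxes and hook lengths at most $pM$. The corresponding simple module $D$ therefore has dimension at least $N!/(pM)^N\ge(M/12)^N$. If $X_D\ne0$, then $\len(X^{\otimes N})\ge\dim D$. Length is supermultiplicative, so $\len(X^{\otimes N})\le\gd(X)^N$. We conclude that
\begin{equation}\label{e:lower}
\vp_X(s_{\kappa_M})>0\quad\Longrightarrow\quad\gd(X)\ge M/12.
\end{equation}
Suppose $\vp_X$ has $\gamma>0$ or infinitely many terms. Then for every $n$ it is a sum of $n$ positive specializations, each positive on $p_1$. The $n$-fold coproduct of a $P_D$ of degree $n$ contains $p_1^{\otimes n}$, so $\vp_X(P_D)>0$ for all $D$. By \eqref{e:lower} this contradicts moderate growth. Hence $\gamma=0$ and there are finitely many terms $(\alpha_r,L_r)$.

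Put $\delta(X)=\sum_rd(L_r)$. For large $s$ and all $j\equiv1\pmod{2p^s}$ we have $\vp_X(p_j)=\sum_rd(L_r)\alpha_r^j$. So $\delta(X)$ is the sum of the coefficients of this exponential sum in $j$. By \eqref{e:addmult}, $\delta$ is additive and multiplicative. It remains to show that $\delta=\gd$.

\emph{Step 4: comparison.} By \eqref{e:size}, $\delta(Z)\ge1$ for $Z\ne0$. So $\len\le\delta$, and hence $\gd\le\delta$.

For the converse, choose $s$ such that the $\Sigma_{L_r}$ of $X$ consist of $2p^s$-th roots of unity. The rays through these roots form a union of fibres, closed under multiplication. By \eqref{e:addmult} and Lemma \ref{l:layers}, $\alpha\Sigma_L$ lies on these rays for every term $(\alpha,L)$ of $\vp_{X^{\otimes n}}$. If $k_i>1$, then $\exp(2\pi\ii/p^i)$ is a ratio of two elements of $\Sigma_L$, so $i\le s+1$. Thus the sequences $L$ that occur lie in a finite set independent of $n$. One of them occurs at least $c\,\delta(X)^n$ times, with $c>0$ independent of $n$.

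By Lemma \ref{l:square}, $\vp_{X^{\otimes2n}}$ has $M\ge c^2\delta(X)^{2n}$ trivial terms. It is the sum of evaluation at $M$ positive numbers and a positive specialization. So it is positive on $s_{\kappa_M}$. Now \eqref{e:lower} gives
\[
\gd(X)^{2n}=\gd(X^{\otimes2n})\ge c^2\delta(X)^{2n}/12 .
\]
Letting $n\to\infty$ yields $\gd(X)\ge\delta(X)$.
\end{proof}

\end{document}
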